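# The Spectrum of Real Multiplicative Functions

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction: the spectrum of a real set
2. Basic results on integral equations
3. The spectrum of $[-\alpha,1]$: Proof of Theorem 1
4. The least sum up to $x$: Proof of Theorem 2
5. Projections of the spectrum: Proof of Theorem 3

## 1. Introduction: the spectrum of a real set

For a non-empty closed subset $S$ of the unit disc, let $\mathcal F(S)$ be the set of completely multiplicative functions whose values at the primes lie in $S$. The *spectrum* $\Gamma(S)$, introduced by Granville and Soundararajan [4], consists of the limits of $\frac1N\sum_{n\le N}f_N(n)$ as $N\to\infty$, with $f_N\in\mathcal F(S)$. For real $S$, finding the spectrum comes down to one question:

*How negative can the sum of a function in $\mathcal F(S)$ be?*

Three cases are easy (see [4, §1]):

- If $1\notin S$, then $\Gamma(S)=\{0\}$.
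- If $S=\{1\}$, then $\Gamma(S)=\{1\}$.
- If $\{1\}\subsetneq S\subset[0,1]$, then $\Gamma(S)=[0,1]$.

Hall [7] proved Heath-Brown's conjecture that $-1\notin\Gamma([-1,1])$. The main theorem of [4], conjectured by Hall and by Montgomery, is that $\Gamma([-1,1])=[\delta_1,1]$ with $\delta_1=-0.656999\ldots$. In particular
$$\sum_{n\le x}f(n)\ge(\delta_1+o(1))x\qquad\text{for all } f\in\mathcal F([-1,1]).\tag{1.1}$$
Later work has carried this over to powerful numbers [2], and has studied logarithmic means closely (see [10] and its references). To our knowledge, the spectrum of $[-\alpha,1]$ has not been found for any $0<\alpha<1$, nor has the true size of the error in (1.1). We settle both questions.

For $0<\alpha\le1$ put $\kappa=1+\alpha$, and let $\rho=\rho_\alpha$ be the continuous function with
$$\rho(u)=1\quad(0\le u\le1),\qquad u\rho'(u)=-\kappa\rho(u-1)\quad(u>1).$$
Let $U$ be its least zero, and set
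$$V=U+1,\qquad \delta(\alpha)=\rho(V).$$

**Theorem 1.** *Let $S\subset[-1,1]$ be closed, with $1\in S$ and $\min S=-\alpha<0$. Then $\Gamma(S)=[\delta(\alpha),1]$.*

Thus the spectrum of every real set is now known. If $\alpha\ge1/\log2-1$, then $U=e^{1/\kappa}$ and
$$\delta(\alpha)=1-\kappa\log(1+e^{1/\kappa})+\kappa^2\int_1^{e^{1/\kappa}}\frac{\log t}{t+1}\,dt .$$
For example, $\delta(1)=\delta_1$ and $\delta(1/2)=-0.317\ldots$.

The proof in [4] combines three terms of inclusion-exclusion with numerical estimates. As $\alpha\to0$ we have $U\to\infty$ (see [5, Proposition 2], where $\rho_\alpha$ is studied), so the extremal example involves arbitrarily many terms. Our argument needs no numerical work, and for $\alpha=1$ it gives a short new proof of (1.1).

Next we determine the error term. Define $\gamma$ and $\gamma_1=-0.0728\ldots$ by $\zeta(1+s)=1/s+\gamma-\gamma_1s+\cdots$.

**Theorem 2.** *Fix $0<\alpha\le1$. Then*
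$$\min_{f\in\mathcal F([-\alpha,1])}\ \sum_{n\le x}f(n)=\delta(\alpha)x+C(\alpha)\frac{x}{\log^2x}+O\Big(\frac x{\log^3x}\Big),$$
*where*
$$C(\alpha)=\Big(\frac{1-\gamma^2}{2}-\gamma_1\Big)\frac{\kappa^2V\rho(U-1)}{U}>0 .$$
*There is a constant $A=A(\alpha)$ such that, for large $x$, every minimizing $f$ has $f(p)=1$ for $p<x^{1/V}/A$ and $f(p)=-\alpha$ for $Ax^{1/V}<p\le x$.*

There is no term of size $x/\log x$, and $C(1)=2.6104\ldots$ is positive. So the $o(1)$ in (1.1) may be deleted.

**Corollary 1.** *If $x$ is large enough, then $\sum_{n\le x}f(n)>\delta_1x+2.61\,x/\log^2x$ for every $f\in\mathcal F([-1,1])$.*

Put $\delta_0=(1+\delta_1)/2=0.171500\ldots$. Taking $f$ to be a Legendre symbol gives:

*Once $x$ is large, more than $\delta_0x$ of the integers up to $x$ are squares modulo $p$, whatever the prime $p$.*

Our method also applies to some complex sets. Write $\operatorname{Ang}(S)=\sup_{1\ne z\in S}|\arg(1-z)|$. Conjecture 2 of [4] extends (1.1) to closed subsets $S\ni1$ of the unit circle. It asserts that
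$$\max_{1\ne\zeta\in S}\ \max_{z\in\Gamma(S)}\operatorname{Re}(\zeta^{-1}z)=1-(1+\delta_1)\cos^2\operatorname{Ang}(S).\tag{1.2}$$
Let $S_k$ be the group of $k$th roots of unity. In [4], (1.2) is proved for $S_2$ and $S_4$, and for general $S$ the upper bound is proved with $56/411$ in place of $1+\delta_1$.

**Theorem 3.** *Fix $k\ge2$ and $1\ne\zeta\in S_k$. Then*
$$\max_{f\in\mathcal F(S_k)}\#\{n\le x: f(n)=\zeta\}=(1-\delta_0+o(1))x.$$

**Corollary 2.** *The conjecture (1.2) holds for every $S_k$, $k\ge2$. It also holds for every subset of $S_k$ containing $1$ and one of $e^{\pm2\pi i/k}$.*

The analogue of Theorem 3 for real additive functions is a problem of Erdős, Ruzsa and Sárközy [3]. As we recall it, Tao indicated in the online discussion of Erdős Problem 786 that the method of [4] yields the constant $1-\delta_0$ there.

We have not proved (1.2) for general $S$. Nor can we say whether $\sum_{n\le x}f(n)>\delta_1x$ holds for all $x\ge1$.

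Section 2 collects what we use from earlier work. The heart of the paper is Theorem 3.1 in §3. Sections 4 and 5 both rest on it, and are independent of each other.

## 2. Basic results on integral equations

We write $F*G(u)=\int_0^uF(t)G(u-t)\,dt$ and $\overline F(u)=\frac1u\int_0^uF(t)\,dt$. A bar always denotes this average.

### 2a. Known results

We quote four results, numbered as in the arXiv version of [4].

**(A)** [4, Theorem 3.3, rescaled]. Let $\chi$ be measurable, with $|\chi|\le1$, and with $\chi=1$ near $0$. There is a unique solution of
$$u\sigma(u)=\chi*\sigma(u)\tag{2.1}$$
with $\sigma=1$ near $0$. It satisfies $|\sigma|\le1$, and
$$\sigma(u)=\sum_{j\ge0}\frac{(-1)^j}{j!}\nu^{*j}([0,u]),\qquad d\nu=\frac{1-\chi(t)}t\,dt.\tag{2.2}$$

**(B)** [4, Theorem 3′]. Suppose that $1\in S$ and that the convex hull of $S$ contains another real point. Then $\Gamma(S)$ is the closure of the set of values $\sigma(u)$, as $\chi$ runs over the functions in (A) with values in that convex hull.

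**(C)** [4, Propositions 1 and 4.4]. Suppose $\operatorname{Ang}(S)<\pi/2$ and $f\in\mathcal F(S)$. Put $y=\exp((\log x)^{2/3})$. Let $g(p)=1$ for $p\le y$ and $g(p)=f(p)$ for $p>y$. Let $\chi(t)=1$ when $x^t\le y$, and otherwise let
$$\chi(t)=\sum_{p\le x^t}g(p)\log p\Big/\sum_{p\le x^t}\log p .$$
Then for fixed $\epsilon>0$, uniformly in $f$ and in $\epsilon\le u\le1$,
$$x^{-u}\sum_{n\le x^u}f(n)=\Theta(f,y)\sigma(u)+o(1),\qquad\Theta(f,y)=\prod_{p\le y}\frac{1-1/p}{1-f(p)/p}.$$

**(D)** (Hall and Tenenbaum [8].) There is an absolute $c>0$ such that every $f\in\mathcal F([-1,1])$ satisfies $\sum_{n\le x}f(n)\ll x\exp\big(-c\sum_{p\le x}(1-f(p))/p\big)$.

We also need a form of Gronwall's inequality (compare [4, Lemmas 3.1 and 3.5]).

**Lemma 2.1.** *Let $F$ be real and continuous on an interval starting at $0$.*

(i) *If $F\le\overline F$, then $\overline F$ is non-increasing.*

(ii) *If $F$ vanishes near $0$ and $0\le F\le A\overline F$ for a constant $A$, then $F=0$.*

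*Proof.* If $F\le A\overline F$, then $u^{-A}\int_0^uF$ has non-positive derivative. Both parts follow. ∎

### 2b. The extremal function

Fix $\alpha$ and write $\delta=\delta(\alpha)$. The function $\rho$ solves (2.1) with $\chi_0=\kappa\mathbf 1_{[0,1]}-\alpha$. In terms of $T(w)=\int_0^w\rho$, this says that for $w\ge1$
$$w\rho(w)=\int_{w-1}^w\rho-\alpha\int_0^{w-1}\rho=T(w)-\kappa T(w-1).\tag{2.3}$$

The zero $U$ exists. Otherwise $\rho$ would be positive and non-increasing, and (2.3) would give $0<\kappa\rho(w-1)-\alpha T(w)\le\kappa\rho(w-1)-\alpha$. Then $w\rho'(w)\le-\alpha$ for all $w>1$, which is impossible. Clearly $U>1$, and $\rho$ decreases strictly on $[1,V]$.

For $s\ge0$ define
$$\Phi_s(x)=\max\big(\alpha(x-s),\,s-x\big),\qquad\Phi(x)=\Phi_0(x)=\max_{-1\le a\le\alpha}ax .$$
These functions are $1$-Lipschitz, and
$$\Phi_s(x)\ge s-x,\qquad\Phi_s(x)\ge\Phi(x)-\alpha s.\tag{2.4}$$
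Put $\phi_s(w)=\Phi_s(\rho(w))$ and $r(w)=\Phi(\rho(w))/\alpha$. Thus $r\ge\max(\rho,0)$, and $r=\rho$ on $[0,U]$.

**Lemma 2.2.** *For $1<w<V$ we have $\rho(w)<\overline\rho(w)$, $\ r(w)<\overline r(w)$, and*
$$\rho(w)=s\Big(\frac\kappa w-\alpha\Big)-\overline{\phi_s}(w),\qquad\text{where } s=\rho(w-1)>0.\tag{2.5}$$
*Moreover $\alpha\overline r(V)=|\delta|$.*

*Proof.* Monotonicity of $\rho$ gives the first inequality, and also the second when $w\le U$. For $U<w\le V$, (2.3) gives
$$\alpha wr(w)=\alpha\int_0^{w-1}\rho-\int_{w-1}^w\rho\le\int_0^w\Phi(\rho)=\alpha w\overline r(w).$$
Equality holds exactly when $\rho\le0$ on $[w-1,w]$, that is, when $w=V$. Finally, for $s=\rho(w-1)$ we have
$$w\overline{\phi_s}(w)=\alpha\int_0^{w-1}(\rho-s)+\int_{w-1}^w(s-\rho)=s(\kappa-\alpha w)-w\rho(w).\qquad∎$$

## 3. The spectrum of $[-\alpha,1]$: Proof of Theorem 1

With §5 in mind, we replace (2.1) by a pair of inequalities.

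**Theorem 3.1.** *Let $\psi:[0,\infty)\to[0,1]$ be measurable, and put $\chi=\kappa\psi-\alpha$. Let $\sigma$ be a continuous real function with $\sigma(0)=1$, such that for all $u\ge0$*
$$\psi*\sigma(u)-(1-\psi)*\Phi(\sigma)(u)\ \le\ u\sigma(u)\ \le\ \chi*\sigma(u).\tag{3.1}$$
*Then $\sigma(u)\ge\delta$ for all $u$. If moreover $\sigma$ satisfies (2.1) and $\sigma(u_2)=\delta$, then $\sigma(u)=\rho(Vu/u_2)$ for $0\le u\le u_2$.*

Since $\chi=\psi-\alpha(1-\psi)$ and $\Phi(x)\ge\alpha x$, equation (2.1) implies (3.1).

*Deduction of Theorem 1.* The convex hull of $S$ is $[-\alpha,1]$. By Theorem 3.1, the values $\sigma(u)$ in (B) lie in $[\delta,1]$. The solution $\rho$ takes every value in that interval. ∎

Here is the plan. We compare $\sigma(u)$ with $\rho(w)$, where $w=w(u)$ increases at a rate governed by $\sigma$ itself. The rate is chosen so that, for all $s\ge0$ at once, the average of $\Phi_s(\sigma)$ up to $u$ is at most that of $\Phi_s(\rho)$ up to $w$. Together with a lower bound for $\int_0^u\psi$, this forces $\sigma(u)\ge\rho(w)$. Once $w$ reaches $V$, the average of $\Phi(\sigma)$ is at most $|\delta|$, and it can never rise again.

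For $\alpha=1$ this last step is taken from [4, Lemma 3.5 and (5.2)]. For non-negative functions, comparison with the Dickman function at a moving argument goes back to Hildebrand [9] (see also [6]), where the argument is fixed by the Euler product.

### 3a. Preliminaries

Write $\Psi(u)=\int_0^u\psi$. From (3.1) we have $|\sigma|\le\overline{|\sigma|}$, so $|\sigma|\le1$ by Lemma 2.1(i). The left inequality in (3.1), with (2.4), gives
$$u\sigma(u)\ge s\big(\kappa\Psi(u)-\alpha u\big)-\int_0^u\Phi_s(\sigma)\qquad(s\ge0).\tag{3.2}$$
The right inequality gives $\alpha u\sigma(u)\le\int_0^u\Phi(\sigma)$, because $-1\le\alpha\chi\le\alpha$. Combining this with the case $s=0$ of (3.2), we obtain
$$\Phi(\sigma(u))\le\overline{\Phi(\sigma)}(u).\tag{3.3}$$

### 3b. Bounding $\Psi$ from below

**Lemma 3.2.** *Let $u>0$ and $1<w<V$ satisfy $\overline\sigma(u)\ge\overline\rho(w)$. Suppose also that either $w\le2$ or $\sigma(u)\ge r(w)$. Then $\Psi(u)\ge u/w$. If equality holds, then $\psi=\mathbf 1_{[0,u/w]}$ almost everywhere on $[0,u]$.*

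*Proof.* Since (3.1) is invariant under dilation, we may take $u=w$. Put $\tau=1*\sigma$, so that $\tau(w)\ge T(w)$. We assume that $\Psi(w)\le1$, and must show that $\psi=\mathbf 1_{[0,1]}$ almost everywhere on $[0,w]$.

The function $D(v)=T(v)-T(v-1)$ decreases on $[1,V]$, and $D(2)=1-\kappa(2\log2-1)>0$.

Suppose first that $D(w)<0$. Then $w>2$, so $\sigma(w)\ge r(w)\ge-\rho(w)/\alpha$. By (3.1) and (2.3),
$$\kappa\Psi(w)\ge\kappa\,\psi*\sigma(w)\ge w\sigma(w)+\alpha\tau(w)\ge\frac\kappa\alpha T(w-1)-\Big(\frac1\alpha-\alpha\Big)T(w)\ge\kappa T(w-1).$$
But $1<w-1<U$, so $T(w-1)>1$. This contradicts $\Psi(w)\le1$.

Hence $D(v)\ge0$ for $1\le v\le w$. Now $T$ increases strictly on $[0,U]$ and decreases strictly on $[U,V]$. So for such $v$, the difference $T(v-t)-T(v-1)$ is positive for $0<t<1$ and negative for $1<t\le v$.

Put $G=(\mathbf 1_{[0,1]}-\psi)*T$. Plainly $G\ge0$ on $[0,1]$. For $1\le v\le w$,
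$$G(v)=\int_0^v\big(\mathbf 1_{[0,1]}(t)-\psi(t)\big)\big(T(v-t)-T(v-1)\big)\,dt+T(v-1)\big(1-\Psi(v)\big),\tag{3.4}$$
and both the integrand and the last term are non-negative.

Integrating the right inequality in (3.1), as in [4, (8.2)], gives $v\tau(v)\le(1+\chi)*\tau(v)$. Likewise $vT(v)=(1+\chi_0)*T(v)$. Thus $E=T-\tau$ satisfies
$$vE(v)\ge(1+\chi)*E(v)+\kappa G(v).$$
Here $0\le1+\chi\le2$, and $E\ge0$ on $[0,1]$. Lemma 2.1(ii), applied to $\max(0,-E)$, shows that $E\ge0$ on $[0,w]$. Therefore $\kappa G(w)\le wE(w)\le0$. So the integrand in (3.4) vanishes almost everywhere when $v=w$, as required. ∎

### 3c. The change of scale

For real $x$ and $1<w<V$, with all functions on the right evaluated at $w$, define
$$\theta(x,w)=\begin{cases}(x-\rho)/(\overline\rho-\rho)&\text{if }x\le\rho,\\ 0&\text{if }\rho\le x\le r,\\ (x-r)/(\overline r-r)&\text{if }r\le x\le\overline r,\\ 1&\text{if }x\ge\overline r.\end{cases}$$
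By Lemma 2.2 this function is locally Lipschitz, and it is at most $1$.

**Lemma 3.3.** *Let $\theta=\theta(x,w)$, and let $\eta$ be the distance from $x$ to $[\rho(w),\overline r(w)]$. Then for all $s\ge0$,*
$$x\ge\theta\overline\rho+(1-\theta)\rho,\qquad\Phi_s(x)\le\theta\overline{\phi_s}+(1-\theta)\phi_s+2\eta.\tag{3.5}$$

*Proof.* If $\rho\le x\le\overline r$, then $0\le\theta\le1$ and
$$\theta\overline\rho+(1-\theta)\rho\le x\le\theta\overline r+(1-\theta)r .$$
By (2.4), the quantity $\theta\overline{\phi_s}+(1-\theta)\phi_s$ is therefore at least $s-x$ and at least $\alpha(x-s)$. This proves (3.5) in that range.

The case $x>\overline r$ follows from the case $x=\overline r$, since $\Phi_s$ is $1$-Lipschitz.

If $x<\rho$, the first claim is an equality. Also $\Phi_s(x)\le\phi_s+\eta$. As $\rho$ is non-increasing on $[0,w]$, we have $|\theta(\overline{\phi_s}-\phi_s)|\le|\theta|(\overline\rho-\rho)=\eta$. The second claim follows. ∎

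We now construct a solution $w(u)$ of
$$uw'(u)=w(u)\big(1-\theta(\sigma(u),w(u))\big).\tag{3.6}$$
We may suppose that $\sigma$ is not identically $1$. Let $u_*=\inf\{u:\sigma(u)<1\}$ and $w_0=\min(U,2)$. Choose $u_0>u_*$ so that $\sigma>\overline\rho(w_0)>0$ on $[0,u_0]$. For $u_*<u\le u_0$, define $w=w(u)\in(1,w_0)$ by
$$\overline\rho(w)=\overline\sigma(u).$$
Then $w\to1$ as $u\to u_*$.

In this range Lemma 3.2 gives $\Psi(u)\ge u/w$, and we have $\int_0^u\Phi_1(\sigma)=u(1-\overline\sigma(u))=u\overline{\phi_1}(w)$. So (3.2) and (2.5), with $s=1$, give $\sigma(u)\ge\rho(w)$. Since $\sigma$ is positive here, (3.1) gives $\sigma\le\overline\sigma$. Thus
$$r(w)=\rho(w)\le\sigma(u)\le\overline\rho(w)=\overline r(w)\qquad(u_*<u\le u_0).\tag{3.7}$$
Differentiating $\overline\rho(w)=\overline\sigma(u)$ now shows that (3.6) holds in this range.

Continue $w$ as the maximal solution of (3.6) with values in $(1,V)$. It is defined on an interval $(u_*,u_1)$, where $u_0<u_1\le\infty$. It is non-decreasing, so if $u_1$ is finite then $w\to V$ as $u\to u_1$.

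Let $\eta(u)$ be the distance from $\sigma(u)$ to $[\rho(w),\overline r(w)]$, and put $\eta=0$ on $[0,u_*]$. By (3.7), $\eta$ vanishes on $[0,u_0]$, and it is continuous on $[0,u_1)$.

For any continuous $F$, equation (3.6) gives
$$\frac d{du}\big(u\overline F(w)\big)=\theta\overline F(w)+(1-\theta)F(w).$$
Integrating (3.5) from $u_*$, we find that for $u_*<u<u_1$ and all $s\ge0$,
$$\overline\sigma(u)\ge\overline\rho(w),\qquad\int_0^u\Phi_s(\sigma)\le u\overline{\phi_s}(w)+2\int_0^u\eta.\tag{3.8}$$

**Lemma 3.4.** *For $u_0\le u<u_1$ we have $\Psi(u)\ge u/w(u)$. If equality holds, then $\psi=\mathbf 1_{[0,u/w(u)]}$ almost everywhere on $[0,u]$.*

*Proof.* Let $v$ be the largest point of $[u_0,u]$ with $\sigma(v)\ge r(w(v))$. It exists by (3.7). For $v<t\le u$ we have $(t/w(t))'=\theta/w\le0$. By (3.8) and Lemma 3.2,
$$\Psi(u)\ge\Psi(v)\ge v/w(v)\ge u/w(u).$$
If equality holds throughout, then $\psi=0$ almost everywhere on $[v,u]$, and Lemma 3.2 determines $\psi$ on $[0,v]$. ∎

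### 3d. Proof that $\sigma\ge\delta$

Let $u_0\le u<u_1$ and take $s=\rho(w-1)>0$. From (3.2), (3.8) and (2.5),
$$\sigma(u)\ge\rho(w)+\kappa s\Big(\frac{\Psi(u)}u-\frac1w\Big)-2\overline\eta(u).\tag{3.9}$$
The middle term is non-negative by Lemma 3.4. In the other direction, (3.3) and the case $s=0$ of (3.8) give $\alpha\sigma(u)\le\alpha\overline r(w)+2\overline\eta(u)$.

Hence $\eta\le(2/\alpha)\overline\eta$, and so $\eta=0$ by Lemma 2.1(ii). In particular $\sigma(u)\ge\rho(w)>\delta$ for $u_*<u<u_1$.

If $u_1$ is finite, let $u\to u_1$ in (3.8) with $s=0$. Using (3.3) and Lemmas 2.1(i) and 2.2, we obtain for all $u\ge u_1$
$$-\sigma(u)\le\Phi(\sigma(u))\le\overline{\Phi(\sigma)}(u)\le\overline{\Phi(\sigma)}(u_1)\le\alpha\overline r(V)=|\delta|.\tag{3.10}$$
Thus $\sigma\ge\delta$ everywhere.

### 3e. Completing the proof of Theorem 3.1

Suppose that (2.1) holds and $\sigma(u_2)=\delta$. Then $u_2\ge u_1$, and equality holds throughout (3.10) at $u_2$. Hence $\overline{\Phi(\sigma)}=\Phi(\sigma)=|\delta|$ on $[u_1,u_2]$, and by continuity $\sigma=\delta$ there.

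The last inequality in (3.10) came from integrating the second inequality of (3.5) with $s=0$. That inequality must therefore be an equality on $(u_*,u_1)$.

For $u$ just below $u_1$ we have $\rho(w)\le\sigma(u)<0\le r(w)$, so $\theta=0$. The equality then reads $\Phi(\sigma(u))=\Phi(\rho(w))$, whence $\sigma(u)=\rho(w)$. By (3.9), equality holds in Lemma 3.4. Letting $u\to u_1$, we find that $\psi=\mathbf 1_{[0,c]}$ almost everywhere on $[0,u_1]$, where $c=u_1/V$.

On $[0,c]$, equation (2.1) says that $\sigma=\overline\sigma$, so $\sigma=1$ there. By (A), $\sigma(u)=\rho(u/c)$ on $[0,u_1]$.

It remains to show that $u_2=u_1$. We know that $\sigma<0$ on $(cU,u_2]$. The equality $-\chi*\sigma(u_2)=\int_0^{u_2}\Phi(\sigma)$ therefore forces $\chi(t)=1$ for almost all $t<u_2-cU=c+(u_2-u_1)$. Since $\chi=-\alpha$ almost everywhere on $(c,u_1)$, we conclude that $u_2=u_1$. ∎

## 4. The least sum up to $x$: Proof of Theorem 2

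Throughout this section $f\in\mathcal F([-\alpha,1])$, and
$$M(t)=\frac1t\sum_{n\le t}f(n),\qquad z=x^{1/V},\qquad L=\log z .$$
Implied constants may depend on $\alpha$. We call $f$ *extremal* if it minimizes $M(x)$. Extremal functions exist by compactness, and by Theorem 1 they satisfy $M(x)\le\delta+o(1)$.

### 4a. A first description of extremal functions

**Lemma 4.1.** *If $f$ is extremal, then $M(z^u)=\rho(u)+o(1)$ uniformly for $\frac12\le u\le V$.*

*Proof.* It suffices to prove this along some subsequence of any given sequence $x\to\infty$. Take $\chi_x$ from (C), reset it to $1$ for $t>1$, and let $\sigma_x$ and $\nu_x$ be as in (A). By Chebyshev's estimate and (D),
$$\nu_x([0,1])\ll\sum_{p\le x}(1-f(p))\log p\int_p^\infty\frac{dt}{t^2\log t}\le\sum_{p\le x}\frac{1-f(p)}p\ll1 .$$

Pass to a subsequence on which $\Theta(f,y)\to\Theta\in[0,1]$, the functions $\chi_x$ have a weak-$*$ limit $\chi$ in $L^\infty$, and the measures $\nu_x$ converge weakly. The limiting measure is $d\nu=(1-\chi(t))\,dt/t$ together with some mass $\beta\ge0$ at $0$.

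Define $\sigma$ from $\nu$ by (2.2). It is continuous, and $\sigma(0)=1$. The convolution powers of the limiting measure have no atoms away from $0$, so $\sigma_x\to e^{-\beta}\sigma$ uniformly on $[\epsilon,\infty)$ for each $\epsilon>0$. Since $|\sigma_x|\le1$, equation (2.1) passes to the limit, and Theorem 3.1 applies to $\sigma$.

By (C) we have $\Theta e^{-\beta}\sigma(1)\le\delta<0$, while $\sigma(1)\ge\delta$. Hence $\Theta e^{-\beta}=1$ and $\sigma(1)=\delta$. Theorem 3.1 gives $\sigma(u)=\rho(Vu)$ on $[0,1]$, and (C) completes the proof. ∎

The mean $M(x)$ is a polynomial in the numbers $f(p)$, and
$$D_p:=p\,\frac{\partial M(x)}{\partial f(p)}=\sum_{j\ge1}\Big(\frac{f(p)}p\Big)^{j-1}M\Big(\frac x{p^j}\Big)=M\Big(\frac xp\Big)+O\Big(\frac1p\Big).\tag{4.1}$$
If $f$ is extremal, then $f(p)=1$ whenever $D_p<0$, and $f(p)=-\alpha$ whenever $D_p>0$.

**Lemma 4.2.** *Fix $0<\epsilon<\frac12$. If $x$ is large and $f$ is extremal, then*
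$$f(p)=1\ \text{ for }p<z^{1-\epsilon},\qquad f(p)=-\alpha\ \text{ for }z^{1+\epsilon}<p\le x.\tag{4.2}$$

*Proof.* For $p<z^{1-\epsilon}$, Lemma 4.1 gives $M(x/p)\le\rho(U+\epsilon)+o(1)$. So $D_p<0$ once $p$ exceeds a constant depending on $\epsilon$. For bounded $p$, the series in (4.1) equals $\delta/(1-f(p)/p)+o(1)$, which is also negative. This proves the first assertion.

Now let $z^{1+\epsilon}<p\le x$. If $x/p\ge\sqrt z$, then $M(x/p)\ge\rho(U-\epsilon)+o(1)$. Otherwise $M(x/p)=\lfloor x/p\rfloor/(x/p)\ge\frac12$, by the first assertion. In both cases $D_p>0$. ∎

### 4b. A sharper passage to the integral equation

Suppose that $f$ satisfies (4.2) for some $1/L\le\epsilon\le\frac12$. There is a function $\chi$ with values in $[-\alpha,1]$, equal to $\chi_0$ outside $[1-\epsilon,1+\epsilon]$, such that
$$\sum_{p\le z^u}\frac{1-f(p)}p=\int_0^u\frac{1-\chi(t)}t\,dt+O(L^{-4})\qquad(0\le u\le V).\tag{4.3}$$
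To construct it, cut $[1-\epsilon,1+\epsilon]$ into $\lfloor L^4\rfloor$ equal intervals $I$. On each, let $\chi$ be the average of $f(p)$, with weights $1/p$, over the primes with $(\log p)/L\in I$. By the prime number theorem these weights sum to $\int_Idt/t+O(L^{-8})$, and (4.3) follows.

Let $\sigma$ be the solution of (2.1) for any $\chi$ with these properties. By (2.2), $\sigma$ is Lipschitz on $[0,V]$ with constant $O(1)$. Put $K(v)=e^{-v}\{e^v\}$, where the braces denote the fractional part. The next lemma is modelled on the approximation to the count of smooth numbers due to de Bruijn [1] and Saias [11].

**Lemma 4.3.** *For $1\le u\le V$,*
$$M(z^u)=\sigma(u)-\int_0^uK(tL)\sigma'(u-t)\,dt+O(L^{-3}).\tag{4.4}$$
*In particular $M(z^u)=\sigma(u)+O(1/L)$.*

*Proof.* Write $f(n)=\sum_{d\mid n}h(d)$, so that $h(p^j)=f(p)^{j-1}(f(p)-1)$. Put $H(u)=\sum_{d\le z^u}h(d)/d$. Let $\lambda$ be the measure with mass $(1-f(p))/p$ at $(\log p)/L$ for each $p\le x$. It has total mass $O(1)$ and is supported in $[\frac12,V]$.

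Terms with a repeated prime contribute $O(z^{-1/2})$, so for $0\le u\le V$
$$H(u)=\sum_{j\le2V}\frac{(-1)^j}{j!}\lambda^{*j}([0,u])+O(z^{-1/2})=\sigma(u)+O(L^{-4}).$$
In the second step we used (4.3) to replace the factors $\lambda$ by $\nu$, one at a time. Next,
$$M(z^u)=z^{-u}\sum_{d\le z^u}h(d)\Big\lfloor\frac{z^u}d\Big\rfloor=H(u)-\int_{(0,u]}K((u-t)L)\,dH(t)+O(1/z),$$
where the error comes from $d=1$. The total variation of $K$ on $[0,VL]$ is $O(L)$. So by partial summation we may replace $H$ by $\sigma$, at a cost of $O(L^{-3})$. ∎

Put $q(t)=(\chi(t)-\chi_0(t))/t$. This is bounded and supported in $[1-\epsilon,1+\epsilon]$. From (2.2), as in [4, Lemma 3.4],
$$\sigma=\rho+\sum_{j\ge1}\frac1{j!}\,q^{*j}*\rho.\tag{4.5}$$
The equation defining $\rho$ shows that $\rho'$ is Lipschitz on $(1,V]$, that $\rho''$ is Lipschitz on $(2,V]$, and that
$$\rho'(U)=-\frac{\kappa\rho(U-1)}U,\qquad\rho'(V)=0,\qquad\rho''(V)=\frac{\kappa^2\rho(U-1)}{UV}.\tag{4.6}$$

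### 4c. Locating the change of sign

Let $f$ be extremal, and let $\epsilon$ be the least number $\ge1/L$ for which (4.2) holds. By Lemma 4.2, $\epsilon=o(1)$. Put $\Delta=\epsilon^2+1/L$ and
$$m=\int q(t)\,dt=\sum_{p\le z}\frac{f(p)-1}p+\sum_{z<p\le x}\frac{f(p)+\alpha}p+O(L^{-4}).\tag{4.7}$$
For $p=z^t$ with $|t-1|\le\epsilon$, we find from (4.1), Lemma 4.3, (4.5) and (4.6) that
$$D_p=\rho(V-t)+m\rho(U-1)+O(\Delta)=\rho(U-1)\Big(\frac\kappa U(t-1)+m\Big)+O(\Delta).\tag{4.8}$$

If $m\ge0$, then (4.8) shows that $f(p)=-\alpha$ for $t>1+O(\Delta)$, and (4.7) gives $m\ll\Delta$. If $m\le0$, then $f(p)=1$ for $t<1-O(\Delta)$, and again $|m|\ll\Delta$.

Returning to (4.8), we see that (4.2) holds with $O(\Delta)$ in place of $\epsilon$. By minimality $\epsilon\ll\epsilon^2+1/L$, and hence $\epsilon\ll1/L$. This is the last assertion of Theorem 2.

### 4d. Completing the proof of Theorem 2

Let $f$ and $\chi$ be as in §4b, with $\epsilon\ll1/L$. Put $\tilde\sigma=\rho+q*\rho+\frac12q*q*\rho$. By (4.5), $\sigma-\tilde\sigma$ has size and total variation $O(L^{-3})$ on $[0,V]$. We may therefore use $\tilde\sigma$ in place of $\sigma$ in (4.4).

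Since $V>2$, on some fixed interval to the left of $V$ we have $\tilde\sigma'=\rho'+q*\rho'+\frac12q*q*\rho'$. The last two terms are Lipschitz there with constant $O(1/L)$. For the first, this is because $\int|q|\ll1/L$ and $\rho'$ is Lipschitz near $U$. For the second, it is because $|q*q|\ll1/L$ and $\rho'$ has bounded variation. Hence
$$\tilde\sigma'(V-t)=\tilde\sigma'(V)-t\rho''(V)+O(t^2+t/L).\tag{4.9}$$
As $\tilde\sigma'$ is bounded, (4.9) holds for almost all $t\in[0,V]$.

The identity $\int_0^\infty K(v)e^{-sv}dv=1/s-\zeta(1+s)/(1+s)$ gives
$$a:=\int_0^\infty K(v)\,dv=1-\gamma,\qquad b:=\int_0^\infty vK(v)\,dv=1-\gamma-\gamma_1 .$$
Insert (4.9) in (4.4), and then use the integral of (4.9) over $0\le t\le a/L$. This gives
$$\begin{aligned}M(x)&=\tilde\sigma(V)-\frac aL\tilde\sigma'(V)+\frac b{L^2}\rho''(V)+O(L^{-3})\\&=\sigma\Big(V-\frac aL\Big)+\Big(b-\frac{a^2}2\Big)\frac{\rho''(V)}{L^2}+O(L^{-3}).\end{aligned}$$
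By (4.6), the second term in the last line is $C(\alpha)/\log^2x$. The first is at least $\delta$, by Theorem 3.1. Since §4c allows us to apply this to an extremal $f$, the lower bound in Theorem 2 follows.

For the upper bound put $c=1-a/(VL)$. Take $f(p)=1$ for $p\le z^c$ and $f(p)=-\alpha$ otherwise. Then $\chi(t)=\chi_0(t/c)$ satisfies (4.3), and $\sigma(u)=\rho(u/c)$. So $\sigma(V-a/L)=\rho(V)=\delta$. ∎

## 5. Projections of the spectrum: Proof of Theorem 3

In this section $\alpha=1$, so that $\Phi(x)=|x|$.

### 5a. The large primes

Let $f\in\mathcal F(S_k)$. Since $\operatorname{Ang}(S_k)=\pi/2-\pi/k$, we may apply (C) to each power $f^j$ with $0\le j<k$. This gives functions $\chi_j$ and $\sigma_j$ (the subscript $0$ now refers to $f^0$). By their definition, $\chi_j=\sum_{\xi\in S_k}\psi_\xi\,\xi^j$, where the $\psi_\xi$ are non-negative and sum to $1$. Also $\psi_1=1$ on $[0,t_0]$, where $x^{t_0}=y$.

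Put $\mu_\xi=\frac1k\sum_j\xi^{-j}\sigma_j$. These functions are real and continuous, they sum to $1$, and
$$u\mu_\xi(u)=\sum_{\omega\in S_k}\psi_\omega*\mu_{\xi/\omega}(u).\tag{5.1}$$
They are non-negative, by Lemma 2.1(ii) applied to $\max(0,-\min_\xi\mu_\xi)$.

**Proposition 5.1.** *For all $\xi\ne1$ and all $u$, we have $\mu_\xi(u)\le1-\delta_0$.*

*Proof.* Put $\psi=\psi_1$, $\ X=2\mu_1-1$ and $Y=1-2\max_{\xi\ne1}\mu_\xi$. Then $X\le Y$, and (5.1) gives
$$uX\le\psi*X-(1-\psi)*Y,\qquad uY\ge\psi*Y-(1-\psi)*\max(X,-Y).\tag{5.2}$$

We shall place a solution of (3.1) between $X$ and $Y$. Let $\sigma=1$ on $[0,t_0]$, and for $u\ge t_0$ let
$$u\sigma(u)=\max\big(uX(u),\ \psi*\sigma(u)-(1-\psi)*|\sigma|(u)\big).\tag{5.3}$$
This Volterra equation has a Lipschitz nonlinearity, so successive approximation gives a continuous solution. Clearly $\sigma\ge X$.

Put $\eta=\max(0,\sigma-Y)$. Then $Y\ge\sigma-\eta$ and $\max(X,-Y)\le|\sigma|+\eta$. By (5.2) and the inequality $X\le Y$, both entries of the maximum in (5.3) are at most $uY(u)+\int_0^u\eta$. Thus $\eta\le\overline\eta$, and so $\eta=0$.

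We now have $X\le\sigma\le Y$. By (5.2) again, both entries in (5.3) are at most $(2\psi-1)*\sigma(u)$. Hence $\sigma$ satisfies (3.1), and Theorem 3.1 gives $Y\ge\sigma\ge\delta_1$. This is the proposition. ∎

### 5b. Restoring the small primes

For $\xi\in S_k$ put
$$\pi_\xi=\prod_{p\le y}\Big(1-\frac1p\Big)\sum_{\substack{f(n)=\xi\\ p\mid n\Rightarrow p\le y}}\frac1n .$$
These numbers sum to $1$, and $\Theta(f^j,y)=\sum_\xi\pi_\xi\xi^j$.

We claim that $\pi_\xi\le\frac12$ for $\xi\ne1$. Introduce the primes one at a time, starting from the unit mass at $1$. A new prime $p$ changes $\pi$ to $\pi'$, where
$$\pi'_\xi=\Big(1-\frac1p\Big)\pi_\xi+\frac1p\,\pi'_{\xi/f(p)} .$$
If $f(p)=1$, nothing changes. Otherwise $\pi'_{\xi/f(p)}\le1-\pi'_\xi$, and then $\pi_\xi\le\frac12$ implies $\pi'_\xi\le\frac12$. This proves the claim.

*Proof of Theorem 3.* By (C) and orthogonality,
$$\frac1x\#\{n\le x:f(n)=\zeta\}=\sum_{\xi\in S_k}\pi_\xi\,\mu_{\zeta/\xi}(1)+o(1).$$
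If $\mu_1(1)\le1-\delta_0$, the sum is at most $1-\delta_0$ by Proposition 5.1. Otherwise it is at most
$$\tfrac12\mu_1(1)+1-\mu_1(1)<\tfrac12(1+\delta_0)<1-\delta_0 .$$

For the lower bound we use the Hall–Montgomery example, as in [4]. Let $f(p)=1$ for $p\le x^{1/(1+\sqrt e)}$, and $f(p)=\zeta$ for larger $p$. Each $n\le x$ has at most two of the larger prime factors, counted with multiplicity. With $-1$ in place of $\zeta$, the mean is $\delta_1+o(1)$. So the proportion of $n\le x$ with exactly one such factor is $1-\delta_0+o(1)$, and all these $n$ have $f(n)=\zeta$. ∎

*Proof of Corollary 2.* If $f(n)\ne\zeta$, then $\operatorname{Re}(\zeta^{-1}f(n))\le\cos(2\pi/k)$. By Theorem 3, the left side of (1.2) is therefore at most
$$1-\delta_0+\delta_0\cos\frac{2\pi}k=1-(1+\delta_1)\sin^2\frac\pi k .$$
This is the right side of (1.2), because $\operatorname{Ang}(S)=\pi/2-\pi/k$. The example above, with $\zeta=e^{\pm2\pi i/k}\in S$, attains the bound, since up to $x$ it takes only the values $1$, $\zeta$ and $\zeta^2$. ∎
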